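\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Energy-critical systems with several speeds]{Energy-critical Wave Systems with Several Speeds and the Quintic Elastic Wave Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study large solutions of quintic Hamiltonian wave systems in $\R^3$ whose components have arbitrary speeds. We prove that all finite energy solutions scatter in the defocusing case. Otherwise we prove the sharp dichotomy between scattering and blow-up below the ground state. We also prove global well-posedness and scattering for the defocusing energy-critical elastic wave equation when Poisson's ratio is at most $0.3$. No symmetry is assumed. These systems have no Lorentz invariance. Soliton-like solutions are excluded by a virial identity in the plane orthogonal to the momentum, combined in the elastic case with a sharp martingale inequality. Self-similar solutions are excluded by a Carleman estimate whose weight is the same for all speeds.
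\end{abstract}

\maketitle

\section{Introduction}

We consider the initial value problem for the energy-critical system
\begin{equation}\label{eq}
\begin{cases}
u_{tt}+Lu+f(u)=0,\qquad (t,x)\in\R\times\R^3,\\
(u,u_t)(0)=(u_0,u_1)\in\HH:=\dot H^1\times L^2 .
\end{cases}
\end{equation}
Here $u$ takes values in $\R^m$ and $f=\nabla F$. We treat two cases.
\begin{itemize}
\item[(D)] \emph{Multiple speeds}: $(Lu)_j=-c_j^2\Delta u_j$ with arbitrary $c_1,\dots,c_m>0$, and $F$ is any real homogeneous polynomial of degree six.
\item[(E)] \emph{Elastic waves}: $m=3$, $Lu=-\mu\Delta u-(\lambda+\mu)\nabla\dv u$ with $\mu>0$, $\lambda\ge-\mu$, and $f(u)=|u|^4u$. Pressure waves have speed $c_1=\sqrt{\lambda+2\mu}$ and shear waves have speed $c_2=\sqrt\mu$.
\end{itemize}
With $Q(u)=\langle Lu,u\rangle$, the conserved energy and momentum are
\[
E(u,u_t)=\frac12\|u_t\|_2^2+\frac12Q(u)+\int F(u)\,dx,\qquad P_j(u)=\int u_t\cdot\partial_ju\,dx .
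\]

For the defocusing scalar equation $u_{tt}-\Delta u+u^5=0$, global regularity is due to Struwe \cite{St} for radial data and to Grillakis \cite{Gr} in general. Shatah and Struwe \cite{SS} treated the energy space, and scattering follows from \cite{BS,BG}. For the focusing sign, Kenig and Merle \cite{KM} showed that a solution with less energy than $W=(1+|x|^2/3)^{-1/2}$ scatters if $\|\nabla u_0\|_2<\|\nabla W\|_2$, and blows up if the inequality is reversed.

Systems with several speeds have mostly been studied for small data. We mention Sideris and Tu \cite{ST}, Sideris \cite{Si} for elasticity, and the recent papers \cite{DLW,GLY}. For dissipative semilinear elastic waves, see \cite{BMS} and its references. To our knowledge, global well-posedness of \eqref{eq} for general large data was open in both cases (D) and (E), even with the defocusing sign.

The scalar proofs depend on having a single light cone. In the defocusing theory, the density in the dilation identity has a sign inside the cone, and this sign is lost between a slow cone and a fast one. In \cite{KM}, a Lorentz transformation shows that the critical element has zero momentum, and self-similar solutions are handled by a Lyapunov functional attached to the cone. None of these tools is available for \eqref{eq}.

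Our starting point is the way Miao and Zheng \cite{MZ} deal with the lack of Lorentz invariance of the Klein-Gordon-Hartree equation. Following Pausader \cite{Pa}, they use a virial identity only in a direction orthogonal to the momentum. This device was recently applied to focusing Schr\"odinger equations in \cite{IKN,IN}. See also \cite{CN} for the Zakharov system, which likewise has no boosts.

Two further difficulties arise here. First, \eqref{eq} is scale invariant, so the critical element may be self-similar, and the virial identity does not exclude this. Second, in case (E) the orthogonal virial is indefinite, because it couples pressure and shear waves.

\begin{definition}
A \emph{solution} on an interval $I\ni0$ is a function $u$ with $\vec u:=(u,u_t)\in C(I;\HH)$ which belongs to $S(J):=L^5_t(J;L^{10}_x)$ for all compact $J\subset I$ and satisfies
\[
u(t)=\dot K(t)u_0+K(t)u_1-\int_0^tK(t-s)f(u(s))\,ds,\qquad K(t)=\frac{\sin (t\sqrt L)}{\sqrt L}.
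\]
Other initial times are treated in the same way. Let $V_0(t)$ be the free group on $\HH$. We say that $u$ \emph{scatters} if $I=\R$ and $\|\vec u(t)-V_0(t)\varphi_\pm\|_\HH\to0$ as $t\to\pm\infty$ for some $\varphi_\pm\in\HH$.
\end{definition}

If $F\ge0$, we put $Q_*=E_*=+\infty$. Otherwise we are in case (D), and we put
\[
m_F=\max\Big\{-6F(z):\sum c_j^2z_j^2=1\Big\},\qquad Q_*=m_F^{-1/2}\|\nabla W\|_2^2,\qquad E_*=\tfrac13Q_* .
\]

\begin{theorem}\label{thmD}
Consider \eqref{eq} in case (D).
\begin{enumerate}
\item If $F\geq0$, then every solution is global and scatters.
\item Suppose that $F$ takes a negative value and that $E(u_0,u_1)<E_*$. If $Q(u_0)<Q_*$, then the solution is global and scatters. If $Q(u_0)>Q_*$, then it blows up in finite time in both directions.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thmE}
Let $-\mu\le\lambda\le\frac32\mu$. For all $(u_0,u_1)\in\HH$, the solution of
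\[
u_{tt}-\mu\Delta u-(\lambda+\mu)\nabla\dv u+|u|^4u=0
\]
is global and scatters.
\end{theorem}

\begin{remark}
(1) The threshold in Theorem \ref{thmD} is sharp. If $z_*$ attains $m_F$, then $m_F^{-1/4}Wz_*$ is a stationary solution with $Q=Q_*$ and $E=E_*$. The case $Q(u_0)=Q_*$, $E<E_*$ does not occur, by \eqref{trap} below.

(2) Theorem \ref{thmE} covers all Poisson ratios $\frac{\lambda}{2(\lambda+\mu)}\in(-1,0.3]$. We do not settle the range $\lambda>\frac32\mu$. The upper bound on $\lambda$ is used only in Lemma \ref{coercive}.
\end{remark}

We outline the proof, which follows the concentration compactness scheme of \cite{KM}. Let $\mathcal W=\{(u_0,u_1):E<E_*,\ Q(u_0)<Q_*\}$ and
\[
\Lambda(E)=\sup\|u\|_{S(I)},\qquad E_{max}=\sup\{E<E_*:\Lambda(E)<\infty\},
\]
where the first supremum is over all solutions in $\mathcal W$ with energy at most $E$. All the scattering statements follow once $E_{max}=E_*$. If $E_{max}<E_*$, there is a nonzero solution which is compact up to translations and dilations. The orthogonal virial identity forces its length scale to vary linearly in time. Rescaling then gives a solution of self-similar type. We show that this solution is smooth and supported in a cone, and we rule it out by unique continuation.

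Section 2 contains the local theory and the proof of blow-up. Section 3 splits one profile off a sequence of solutions. The critical element is constructed in Section 4 and excluded in Section 5.

\section{Preliminaries}

\subsection{Notation}
We use the norm $\|(u_0,u_1)\|_\HH^2=Q(u_0)+\|u_1\|_2^2$, for which $V_0(t)$ is unitary. We write $x'=(0,x_2,x_3)$, $\nabla'=(0,\partial_2,\partial_3)$ and $\Box_c=\partial_t^2-c^2\Delta$. Let $\chi$ be a radial cutoff equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$, and let $\chi_R=\chi(\cdot/R)$. For $N>0$ we put $P_{\le N}=\chi_N(D)$, $P_{>N}=1-P_{\le N}$ and $P_N=P_{\le N}-P_{\le N/2}$.

Let $\mathcal G$ be the group of the unitary maps
\[
g_{h,y}(u_0,u_1)=\Big(h^{-1/2}u_0\big(\tfrac{\cdot-y}h\big),\ h^{-3/2}u_1\big(\tfrac{\cdot-y}h\big)\Big),\qquad h>0,\ y\in\R^3 .
\]
If $g_n$ leaves every compact subset of $\mathcal G$, then $g_n\varphi\rightharpoonup0$ for each $\varphi\in\HH$. The rescaling $u^{(T)}(t,x)=T^{1/2}u(Tt,Tx)$ preserves the equation, the energy and the $S$ norm.

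We have $Lu=-\sum_j\partial_j\Sigma_j(u)$, where $\Sigma_j(u)=\operatorname{diag}(c_k^2)\,\partial_ju$ in case (D) and $\Sigma_j(u)=\mu\partial_ju+(\lambda+\mu)(\dv u)e_j$ in case (E). In both cases $\sum_j\Sigma_j(u)\cdot\partial_ju\sim|\nabla u|^2$ pointwise.

\subsection{Strichartz estimates}
We can write $L=-\sum_jc_j^2\Delta\Pi_j$, where the $\Pi_j$ are the coordinate projections or the Helmholtz projections. These are bounded on $L^r$ for $1<r<\infty$. Hence the scalar dispersive and Strichartz estimates \cite{GV} give
\begin{gather}
\|K(t)P_Ng\|_6\lesssim(N|t|)^{-2/3}\|\nabla g\|_{6/5},\label{disp}\\
\|\vec u\|_{L^\infty\HH}+\|u\|_{S}+\|u\|_{L^4L^{12}}\lesssim\|\vec u(t_0)\|_\HH+\|u_{tt}+Lu\|_{L^1L^2}.\label{str}
\end{gather}
By H\"older's inequality,
\begin{gather}
\|f(u)-f(v)\|_{L^1L^2}\lesssim(\|u\|_S^4+\|v\|_S^4)\|u-v\|_S,\label{nl}\\
\|\nabla f(u)\|_{L^1L^{6/5}}\lesssim\|u\|_{L^4L^{12}}^4\|\nabla u\|_{L^\infty L^2}.\label{nl2}
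\end{gather}
The usual contraction argument in $S$, which needs only \eqref{str} and \eqref{nl}, gives the following.

\begin{lemma}\label{local}
There is $\delta_*>0$ with this property. If the free solution has $S(I)$ norm $\delta\le\delta_*$, then the solution exists on $I$ and $\|u\|_{S(I)}\le2\delta$. The initial time may be $\pm\infty$. Each datum has a unique maximal solution. If its $S$ norm is finite forward in time, then it is forward global and scatters forward. The same holds backward.
\end{lemma}

Conservation laws and their localized forms are justified by mollifying in $x$, since $f(u)\in L^1_{loc}L^2$. The local energy identity shows that the linear equation has a finite propagation speed $\bar c$. So \eqref{str} and \eqref{nl} can be restricted to domains of dependence, and \eqref{eq} has the same property.

\subsection{Perturbation lemma}
\begin{lemma}\label{pert}
Let $\vec w\in C(I;\HH)$ satisfy $w_{tt}+Lw+f(w)=e$ and $\|w\|_{S(I)}\le A$. Let $u$ be a maximal solution with
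\[
\|\vec u(t_0)-\vec w(t_0)\|_\HH+\|e\|_{L^1(I;L^2)}\le\epsilon\le\epsilon_1(A)
\]
for some $t_0\in I$. Then $u$ exists on $I$, and $\|u-w\|_{S(I)}+\|\vec u-\vec w\|_{L^\infty(I;\HH)}\le C(A)\epsilon$.
\end{lemma}

\begin{proof}
Split $I$ into $C(A)$ intervals on which $\|w\|_S$ is below a small constant. On each of them, \eqref{str}, \eqref{nl} and continuity bound the difference by a constant times the sum of its initial size and $\epsilon$. Iterating gives the claim.
\end{proof}

\subsection{The potential well}
Put $Z(u)=-6\int F(u)\,dx$ and $J(u)=\frac12Q(u)-\frac16Z(u)$. The sharp Sobolev inequality \cite{Ta} reads $\|v\|_6^6\le\|\nabla W\|_2^{-4}\|\nabla v\|_2^6$. Applied to $v=(\sum c_j^2u_j^2)^{1/2}$, it gives
\begin{equation}\label{sob}
Z(u)\le Q(u)^3/Q_*^2 .
\end{equation}
This is trivially true when $F\geq 0$. It follows that
\begin{equation}\label{trap}
Q(u_0)\le Q_*\quad\Longrightarrow\quad Z(u_0)\le Q(u_0)\ \text{ and }\ \|(u_0,u_1)\|_\HH^2\le3E(u_0,u_1).
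\end{equation}
By continuity, $\mathcal W$ and $\{E<E_*,\,Q>Q_*\}$ are invariant under the flow. Lemma \ref{local} shows that $E_{max}>0$.

\begin{proof}[Proof of blow-up in Theorem \ref{thmD}]
We use the concavity method \cite{Le} together with finite propagation speed, as in \cite{KM}. Suppose that $u$ is forward global. Let $v$ be the solution with data $\chi_R(u_0,u_1)$, and let $y=\|v\|_2^2$. For large $R$ we have $Q(v)>Q_*$ and
\[
y''=8\|v_t\|_2^2+4Q(v)-12E(\vec v)\ge8\|v_t\|_2^2+\delta ,
\]
with $\delta>0$ independent of $R$. Hence $yy''\ge2(y')^2$, and $1/y$ is concave.

Let $\ell=1+\|\chi_Ru_0\|_2$. Then $\ell=o(R)$ and $|y'(0)|\lesssim\ell$. Unless $v$ has already blown up, there is a first time $t_0\lesssim\ell$ with $y'(t_0)\ge\ell$, and $y(t_0)\lesssim\ell^2$. By concavity, $v$ blows up by the time $t_0+y(t_0)/y'(t_0)\le C\ell$.

On the other hand, $v=u$ for $|x|<R-\bar ct$. For a large $R_0$ independent of $R$, $v$ agrees with a small global solution for $|x|>R_0+\bar ct$. If $R$ is large, these two regions cover $[0,C\ell]\times\R^3$. So the $S$ norm of $v$ stays finite, contrary to Lemma \ref{local}. Negative times are treated in the same way.
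\end{proof}

\section{Profile decomposition}

It is enough to split off a single profile. The remainder will be controlled by induction on the energy, in the spirit of \cite{Bo}.

\subsection{The linear profile}
\begin{lemma}\label{lin}
Let $v_n$ be free solutions, bounded in $\HH$, with $\|v_n\|_{S(\R)}\ge\delta_*$. Pass to a subsequence and apply suitable dilations and space-time translations, which carry the time $0$ to a time $\tau_n$. Then either $\tau_n\equiv0$ or $\tau_n\to\pm\infty$, and
\[
\vec v_n(0)=\varphi+r_n,\qquad\varphi\ne0,\qquad r_n\rightharpoonup0 .
\]
Moreover $\|\vec v_n\|_\HH^2=\|\varphi\|_\HH^2+\|r_n\|_\HH^2+o(1)$ and
\begin{equation}\label{dec}
E(\vec v_n(\tau_n))=E(V_0(\tau_n)\varphi)+E(V_0(\tau_n)r_n)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
We have $\|v\|_S\le\|v\|_{L^\infty L^6}^{1/5}\|v\|_{L^4L^{12}}^{4/5}$. The refined Sobolev inequality \cite{GMO} states that
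\[
\|g\|_6\lesssim\|\nabla g\|_2^{1/3}\Big(\sup_NN^{-1/2}\|P_Ng\|_\infty\Big)^{2/3}.
\]
So we may arrange that $|P_1v_n(0,0)|\gtrsim1$, which gives a nonzero weak limit. If $\tau_n$ is bounded, a further time translation makes it zero.

It remains to decouple the potential energy. If $\tau_n\equiv0$, the error is $O(\int|\varphi_0||r_{n,0}|^5+|\varphi_0|^5|r_{n,0}|)$, where the index $0$ denotes the first component. This tends to zero by Rellich's theorem. If $|\tau_n|\to\infty$, the first component of $V_0(\tau_n)\varphi$ tends to zero in $L^6$ by dispersion.
\end{proof}

\subsection{The nonlinear remainder}
\begin{lemma}\label{rem}
Let $r_n,\tau_n$ be as above. Let $w_n$ be global solutions with $\vec w_n(\tau_n)=V_0(\tau_n)r_n$ which are bounded in $S(\R)$. Then for every $v\in S(\R)$,
\[
\|f(v+w_n)-f(v)-f(w_n)\|_{L^1L^2}\to0 .
\]
\end{lemma}

\begin{proof}
By \eqref{str}, $\vec w_n$ is bounded in $L^\infty\HH$ and $w_n$ is bounded in $L^4L^{12}$. Every subsequence has a further one which converges in $C_{loc}(\R;L^2_{loc})$ to some $w\in S(\R)$. Then $f(w_n(s))\rightharpoonup f(w(s))$ in $L^{6/5}$ for each $s$.

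Pair the Duhamel formula for $w_n(t)$ with a function $\psi$ such that $\hat\psi\in C_c^\infty(\R^3\setminus0)$. The free term tends to zero because $r_n\rightharpoonup0$. By \eqref{disp} and \eqref{nl2}, the times $|t-s|>T$ contribute $O(T^{-2/3})$, uniformly in $n$. Hence, with $\tau=\lim\tau_n$,
\[
w(t)=-\int_\tau^tK(t-s)f(w(s))\,ds .
\]
On the interval between $\tau$ and any $t$ this gives $\|w\|_S\lesssim\|w\|_S^5$. By continuity, $w=0$.

Interpolating with $L^\infty L^6$, we get $w_n\to0$ locally in $L^{5/2}L^5$. Approximating $v$ by test functions, we find $\||v||w_n|\|_{L^{5/2}L^5}\to0$. This proves the lemma, since the expression to be estimated is $O\big(|v||w_n|(|v|+|w_n|)^3\big)$.
\end{proof}

\section{Concentration compactness}

\begin{proposition}\label{crit}
Suppose that $E_{max}<E_*$. Then there are a maximal solution $u:I\times\R^3\to\R^m$ in $\mathcal W$ with positive energy, functions $h:I\to(0,\infty)$ and $x:I\to\R^3$, and a compact set $\mathcal K\subset\HH\setminus\{0\}$ such that
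\[
g_{h(t),x(t)}^{-1}\vec u(t)\in\mathcal K\qquad\text{for all }t\in I .
\]
\end{proposition}

\begin{proof}
Let $u_n$ be solutions in $\mathcal W$ with $\limsup E(\vec u_n)\le E_{max}$, whose $S$ norms tend to infinity on both sides of $t=0$. We claim that a subsequence of $\vec u_n(0)$ converges modulo $\mathcal G$.

By Lemma \ref{local}, we can apply Lemma \ref{lin} to the corresponding free solutions. Let $v$ be the solution with $\vec v(\tau_n)-V_0(\tau_n)\varphi\to0$, and let $w_n$ be the solution with $\vec w_n(\tau_n)=V_0(\tau_n)r_n$. The squared norms of both data are at most $3E_{max}+o(1)<Q_*$. So \eqref{trap} and \eqref{dec} give
\[
E(\vec v)\ge\tfrac13\|\varphi\|_\HH^2,\qquad E(\vec w_n)\ge\tfrac13\|r_n\|_\HH^2,\qquad E(\vec v)+E(\vec w_n)\le E_{max}+o(1).
\]
Suppose that $\liminf\|r_n\|_\HH>0$. Then $v$ and $w_n$ lie in $\mathcal W$, and their energies stay uniformly below $E_{max}$. They are therefore global and bounded in $S(\R)$. Lemmas \ref{rem} and \ref{pert} now bound $u_n$ in $S$, a contradiction.

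Thus $r_n\to0$ along a subsequence. If $|\tau_n|\to\infty$, the free solution is small in $S$ on one side of $\tau_n$, which is again impossible. So $\tau_n\equiv0$, and the claim is proved.

A sequence $u_n$ as above exists by the definition of $E_{max}$. Let $u$ be the maximal solution whose datum is the limit. It lies in $\mathcal W$ by \eqref{trap}. By Lemma \ref{pert}, its $S$ norm is infinite in both directions, so its energy is positive. The claim applies to $u(\cdot+t_n)$ for any $t_n\in I$.

To choose the parameters, let $\ell(\varphi)=\|\varphi_0\|_{L^2(B_1)}+\|\varphi_1\|_{H^{-1}(B_1)}$. This seminorm is weakly sequentially continuous. The function $\varphi\mapsto\sup_g\ell(g^{-1}\varphi)$ is continuous, $\mathcal G$-invariant and positive for $\varphi\ne0$. By the claim, it is bounded below on the orbit of $u$. Choose $g(t)=g_{h(t),x(t)}$ with $\ell(g(t)^{-1}\vec u(t))\ge c>0$. If $g_n^{-1}\vec u(t_n)$ converges, then $g(t_n)^{-1}g_n$ must stay in a compact subset of $\mathcal G$. Hence $g(t_n)^{-1}\vec u(t_n)$ has a convergent subsequence.
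\end{proof}

We call $u$ the critical element.

\begin{corollary}\label{param}
There are $\delta_0,\beta>0$ such that $t\pm\delta_0h(t)\in I$ for all $t\in I$, and for $t_1<t_2$ in $I$,
\begin{gather}
h(t_2)+|x(t_2)-x(t_1)|\lesssim h(t_1)+t_2-t_1,\label{speed}\\
\int_{t_1}^{t_2}\|\nabla'u\|_2^2\,dt\ge\beta(t_2-t_1)-Ch(t_2).\label{lower}
\end{gather}
\end{corollary}

\begin{proof}
The solutions with data in $\mathcal K$ exist on a common interval $[-\delta_0,\delta_0]$. Their values form a compact set $\mathcal K'\not\ni0$, so $\{g:g\mathcal K\cap\mathcal K'\neq\emptyset\}$ is relatively compact in $\mathcal G$. Hence
\[
h(t')\sim h(t),\qquad|x(t')-x(t)|\lesssim h(t)\qquad\text{if }|t'-t|\le\delta_0h(t).
\]
A solution with $\nabla'u\equiv0$ on a time interval vanishes. By compactness, the average of $\|\nabla'u\|_2^2$ over $[t,t+\delta_0h(t)]$ is therefore at least some $\beta>0$.

Put $s_0=t_1$ and $s_{k+1}=s_k+\delta_0h(s_k)$. Since $h$ is locally bounded below, $s_k\le t_2<s_{k+1}$ for some $k$. Summing over these intervals gives both estimates.
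\end{proof}

\section{Extinction of the critical element}

Let $u$ be the critical element. Equation \eqref{eq} is invariant under $u\mapsto u(Ox)$ in case (D) and under $u\mapsto O^{-1}u(Ox)$ in case (E), for any rotation $O$. So we may assume that
\begin{equation}\label{mom}
P_2(u)=P_3(u)=0 .
\end{equation}

\subsection{The orthogonal virial functional}
We shall use the multiplier $x'\cdot\nabla'u+u+Mu$. In case (D) we take $M=0$. In case (E) we take the Fourier multiplier
\[
M=a\,\mathcal B(aD_1,D'),\qquad\mathcal B(\xi)z=\frac{\xi_1}{|\xi|^2}\big(z_1\xi'-(\xi'\cdot z)e_1\big),\qquad a=0.304 .
\]
It is real and skew-adjoint, it commutes with translations and dilations, and it is bounded on $L^2$, $L^6$ and $\dot H^1$. The associated functional is
\[
G(u)=\sum_{j=2,3}\int\Sigma_j(u)\cdot\partial_ju\,dx+\langle Lu,Mu\rangle+4\int F(u)\,dx+\int f(u)\cdot Mu\,dx .
\]
The purpose of $M$ is to weaken the coupling of pressure and shear waves in the first term. The price is the last term, which the next lemma controls.

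\begin{lemma}\label{numrad}
For $u\in L^6(\R^3;\R^3)$ we have $\big|\int|u|^4u\cdot\mathcal B(D)u\,dx\big|\le2.19\,\|u\|_6^6$.
\end{lemma}

\begin{proof}
We use the heat martingales of \cite{NV,BM} and Burkholder's inequality \cite{Bu}, in the following form \cite{BW}. Let $X,Y$ be continuous $\R^3$-valued martingales such that $|Y_0|\le|X_0|$ and the difference $\langle X\rangle-\langle Y\rangle$ of their quadratic variations is nondecreasing. Then
\begin{equation}\label{burk}
\mathbb E|Y_T|^6\le5^6\,\mathbb E|X_T|^6 .
\end{equation}

\emph{Step 1. The polynomial $p(w)=(3w)^6-(1-w)^6-\frac{63}8w+2$ is positive on $\R$.}
We have $p''=30\big(729w^4-(1-w)^4\big)$. So $p$ is concave on one interval contained in $(-0.24,0.17)$, and convex on the two complementary half-lines. It suffices to check the minimum on each closed half-line. Direct evaluation gives
\begin{align*}
p(0.27)&>0.0048,& -0.36&<p'(0.27)<0<p'(0.28),\\
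p(-0.33)&>0.0053,& -0.03&<p'(-0.33)<0<p'(-0.32).
\end{align*}
The tangent lines at $0.27$ and $-0.33$ show that both minima exceed $0.001$.

\emph{Step 2. A pointwise inequality.}
Let $\gamma=\frac{49}{50}$ and $k=\frac{76}{15}$. For $\mathbf f,\mathbf g\in\R^3$ put
\[
X=\mathbf f-\tfrac\gamma{15}\mathbf g,\qquad Y=\tfrac15\mathbf f+\gamma\mathbf g,\qquad\text{so that}\quad5X=k\mathbf f-\tfrac13Y .
\]
We claim that, with $\nu=\gamma^{-1}\big(\frac{16}{21}k-\frac15\big)<3.736$,
\begin{equation}\label{point}
|Y|^6-5^6|X|^6\ge\tfrac{21}8k^5\gamma\,\big(|\mathbf f|^4\mathbf f\cdot\mathbf g-\nu|\mathbf f|^6\big).
\end{equation}
By homogeneity and continuity we may take $|\mathbf f|=1$. For fixed $|Y|$, both $|X|^2$ and $\mathbf f\cdot\mathbf g$ are affine in $\mathbf f\cdot Y$. So the left side minus the right side is concave in $\mathbf f\cdot Y$, and it suffices to take $Y=3kw\,\mathbf f$ with $w\in\R$. In that case the difference equals $k^6p(w)$, and Step 1 applies.

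\emph{Step 3. Martingales.}
Define a linear map $\mathcal A$ on $3\times3$ matrices as follows. For $j=2,3$, let
\begin{gather*}
(\mathcal AH)_{11}=-\tfrac1{\sqrt2}(H_{22}+H_{33}),\qquad(\mathcal AH)_{jj}=\tfrac1{\sqrt2}H_{11},\\
(\mathcal AH)_{j1}=H_{1j},\qquad(\mathcal AH)_{1j}=-H_{j1},
\end{gather*}
and let the other entries be zero. In the Frobenius inner product,
\[
H:\mathcal AH=0,\qquad|\mathcal AH|\le|H|,\qquad(2-\sqrt2)\,\mathcal A(z\otimes\xi)\xi=|\xi|^2\mathcal B(\xi)z .
\]
By density we may take $u\in C_c^\infty$. Let $v=e^{(T-t)\Delta/2}u$ and $\tilde v=e^{(T-t)\Delta/2}(|u|^4u)$. Let $b_t$ be Brownian motion started at $x$, and put
\[
\mathbf f_t=v(t,b_t),\qquad H_t=\big(\partial_jv_i(t,b_t)\big)_{ij},\qquad\mathbf g_t=\pm\int_0^t\mathcal AH_s\,db_s .
\]
Then $d\mathbf f=H\,db$. The martingales $X,Y$ formed as in Step 2 satisfy $|Y_0|\le|X_0|$ and
\[
\frac d{dt}\big(\langle X\rangle-\langle Y\rangle\big)=\tfrac{24}{25}|H|^2-\tfrac{224}{225}\gamma^2|\mathcal AH|^2\ge0 .
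\]
By \eqref{burk} and \eqref{point}, $\mathbb E\,|\mathbf f_T|^4\mathbf f_T\cdot\mathbf g_T\le\nu\,\mathbb E|\mathbf f_T|^6$. Now $|\mathbf f_T|^4\mathbf f_T=\tilde v(T,b_T)$. We apply It\^o's isometry and integrate over the starting point $x$ to get
\[
\pm\int_0^T\!\!\int\nabla\tilde v:\mathcal A\nabla v\,dx\,dt\le\nu\|u\|_6^6 .
\]
By Plancherel's theorem, the integral tends to $(2-\sqrt2)^{-1}\int|u|^4u\cdot\mathcal B(D)u\,dx$ as $T\to\infty$. Finally, $(2-\sqrt2)\nu<2.19$.
\end{proof}

\begin{lemma}\label{coercive}
In case (D), and in case (E) with $\lambda\le\frac32\mu$, the critical element satisfies $G(u(t))\ge c\|\nabla'u(t)\|_2^2$ for some $c>0$ and all $t\in I$.
\end{lemma}

\begin{proof}
\emph{Case (D).} Let $Q'=\sum c_j^2\|\nabla'u_j\|_2^2$ and $Q_1=Q-Q'$. Then
\[
G=Q'-\tfrac23Z,\qquad J=\tfrac12Q_1+\tfrac14Q'+\tfrac14G .
\]
If $F\ge0$ there is nothing to prove. Otherwise apply \eqref{sob} to $u(sx_1,x_2,x_3)$ with $s^2=Q'/(2Q_1)$. This gives $Z\le\frac{27}4Q_1(Q')^2/Q_*^2$. If $G\ge0$, then $Q_1Q'\le2J^2$, and hence
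\begin{equation}\label{Gb}
G\ge\big(1-J^2/E_*^2\big)Q' .
\end{equation}
Since $0\le J(u(t))\le E_{max}<E_*$, it remains to exclude $G(u)<0$. In that case $G(su)=0$ for some $s\in(0,1)$. Also $0\le J(su)\le J(u)$, because $Z(u)\le Q(u)$. This contradicts \eqref{Gb} for $su$.

\emph{Case (E).} The operator $M$ is conjugate to $a\mathcal B(D)$ by a dilation of $x_1$. By Lemma \ref{numrad}, the last two terms of $G$ add up to at least $(\frac23-2.19a)\|u\|_6^6\ge0$.

The first two terms are given by a quadratic form $q(\xi,z)$ in $z=\hat u(\xi)$, which is homogeneous of degree two in $\xi$. Let $\xi=\cos\theta\,e_1+\sin\theta\,n$, where $n\perp e_1$ is a unit vector and $0\le\theta\le\pi$. Put $z_p=\xi\cdot z$ and $z_s=(\cos\theta\,n-\sin\theta\,e_1)\cdot z$. Then
\[
\xi'\cdot z=\sin^2\theta\,z_p+\sin\theta\cos\theta\,z_s,\qquad
\xi\cdot M(\xi)z=-\frac{a^2\sin\theta\cos\theta}{a^2\cos^2\theta+\sin^2\theta}\,z_s .
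\]
Since $M(\xi)$ is real and antisymmetric, it follows that
\begin{align*}
q&=\mu|\xi'|^2|z|^2+(\lambda+\mu)\operatorname{Re}\big[\overline{\xi\cdot z}\,(\xi'\cdot z+\xi\cdot M(\xi)z)\big]\\
&=\sin^2\theta\Big[c_2^2|z|^2+(c_1^2-c_2^2)\Big(|z_p|^2+\frac{(1-a^2)\sin\theta\cos\theta}{a^2\cos^2\theta+\sin^2\theta}\operatorname{Re}(\bar z_pz_s)\Big)\Big].
\end{align*}
The fraction has modulus at most $\frac{1-a^2}{2a}$. So the cross term in the bracket is at most $\vartheta(c_1^2|z_p|^2+c_2^2|z_s|^2)$ in modulus, where
\[
\vartheta=\frac{1-a^2}{4a}\Big(\frac{c_1}{c_2}-\frac{c_2}{c_1}\Big).
\]
For $1\le c_1^2/c_2^2\le\frac72$ we have $\vartheta\le0.7464\times1.3364<1$. Thus $q\ge(1-\vartheta)c_2^2|\xi'|^2|z|^2$.
\end{proof}

\subsection{Exclusion of soliton-like behavior}
\begin{proposition}\label{virial}
There is $\delta>0$ such that $h(t_1)+h(t_2)\ge\delta(t_2-t_1)$ for all $t_1<t_2$ in $I$.
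\end{proposition}

\begin{proof}
Let $T=t_2-t_1$, and suppose that $h(t_1)+h(t_2)<\delta T$ with $\delta\le1$. Translate so that $x(t_1)=0$. By \eqref{speed}, $h(t)+|x(t)|\le C_0T$ on $[t_1,t_2]$. Let $R=AT$ with $A\ge2C_0$, and define
\[
\mathcal V(t)=-\int\chi_R\,u_t\cdot(x'\cdot\nabla'u+u+Mu)\,dx .
\]
We differentiate and integrate by parts, using $u\cdot f(u)=6F(u)$ and $\int u_t\cdot Mu_t=0$. The terms in $|u_t|^2$ cancel up to errors supported in $|x|\ge R$, and so do the terms in the full density $\sum_j\Sigma_j(u)\cdot\partial_ju$. We obtain
\[
\mathcal V'(t)=G(u(t))+O\Big(\sum_{v\in\{u,Mu\}}\int_{|x|\ge R}|\nabla_{t,x}v|^2+\frac{|v|^2}{|x|^2}+|v|^6\,dx\Big).
\]
For $|x|\ge R$ we have $|x|\sim|x-x(t)|\ge Ah(t)/(2C_0)$. The sets $\mathcal K$ and $M\mathcal K$ are compact. So by the Hardy and Sobolev inequalities, the error tends to zero uniformly as $A\to\infty$. Fix a large $A$. Lemma \ref{coercive} and \eqref{lower} then give a constant $c_0>0$ such that, for all small $\delta$,
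\begin{equation}\label{grow}
\mathcal V(t_2)-\mathcal V(t_1)\ge c_0T .
\end{equation}

Now let $t\in\{t_1,t_2\}$ and $d(x)=\min(|x-x(t)|,R)$. By \eqref{mom}, we may replace $\chi_Rx'$ by $\chi_Rx'-x(t)'$ in the first term of $\mathcal V(t)$. This is the only use of the orthogonality to the momentum. Both $|\chi_Rx'-x(t)'|$ and $\chi_R|x-x(t)|$ are $O(d)$. By Hardy's inequality, for any $\rho>0$,
\[
|\mathcal V(t)|\lesssim\|d\,u_t(t)\|_2\lesssim\rho\,\delta T+AT\sup_{\varphi\in\mathcal K}\|\varphi_1\|_{L^2(|x|>\rho)} .
\]
If we choose $\rho$ large and then $\delta$ small, this contradicts \eqref{grow}.
\end{proof}

Let us call a solution $u$ on $(0,\infty)$ \emph{of self-similar type} if $\{\vec u^{(T)}(1):T>0\}$ is precompact in $\HH$.

\begin{corollary}\label{ss}
Under the hypotheses of Lemma \ref{coercive}, if $E_{max}<E_*$, then there is a solution of self-similar type with positive energy.
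\end{corollary}

\begin{proof}
If $\sup I=\infty$, then Proposition \ref{virial} and \eqref{speed} give $h(t)\sim t$ and $|x(t)|\lesssim t$ for large $t$.

If $T_+=\sup I<\infty$, then $\delta_0h(t)\le T_+-t$. Letting $t_2\to T_+$ in Proposition \ref{virial}, we get $h(t)\sim T_+-t$. By \eqref{speed}, $x(t)$ converges at the rate $T_+-t$. After a translation and a reversal of time, $h(t)\sim t$ and $|x(t)|\lesssim t$ for small $t>0$.

In both cases $\vec u^{(T)}(1)$ stays in a compact set $\mathcal K_1$ as $T\to\infty$ or $T\to0$, respectively. By the local theory on $\mathcal K_1$, these $u^{(T)}$ are bounded in $S(J)$ for each compact $J\subset(0,\infty)$. Take such a sequence $T_n$ for which $\vec u^{(T_n)}(1)$ converges. By Lemma \ref{pert}, $u^{(T_n)}$ converges on each $J$. The limit $v$ is a solution with the same energy, and $\vec v^{(T)}(1)\in\mathcal K_1$ for all $T>0$.
\end{proof}

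\subsection{Regularity of solutions of self-similar type}
From now on we use neither the sign of $F$, nor the size of the energy, nor the upper bound on $\lambda$. The way we gain regularity goes back to Killip, Tao and Visan \cite{KTV}.

\begin{lemma}\label{smooth}
A solution of self-similar type is smooth and supported in $\{|x|\le\bar ct\}$, and
\begin{equation}\label{typeI}
|\partial_{t,x}^\alpha u(t,x)|\le C_\alpha t^{-1/2-|\alpha|}\qquad\text{for all }\alpha .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\rho>0$. By compactness, $(1-\chi_\rho)\vec u(t_0)\to0$ in $\HH$ as $t_0\to0$. Small data theory and finite speed show that $u(t)=0$ for $|x|>2\rho+\bar ct$. Letting $\rho\to0$ gives the support property.

By Lemma \ref{pert}, the family $u^{(T)}$ is precompact in $S([1,2])$. It is also bounded in $L^4L^{12}$ on that interval. For $A\ge1$, define the nonincreasing functions
\begin{align*}
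\mathcal S(A)&=\sup_{T>0,\,B\ge A}\|P_{>B}u^{(T)}\|_{S([1,2])},\\
\mathcal N(A)&=\sup_{T>0,\,B\ge A}\|P_{>B}f(u^{(T)})\|_{L^1([1,2];L^2)} .
\end{align*}
Then $\mathcal S(A)\to0$ as $A\to\infty$. Below we write $u$ for any $u^{(T)}$, and all bounds are uniform in $T$. Compactness also gives, for each $A>0$,
\begin{equation}\label{nowaste}
\|P_{>A}\vec u(t)\|_\HH\to0\qquad\text{as }t\to\infty .
\end{equation}

Let $v=P_{\le A^{3/4}}u$. On $[1,2]$ we have
\[
\|P_{>A}f(v)\|_{L^1L^2}\lesssim A^{-1}\|v\|_S^4\|\nabla v\|_S\lesssim A^{-1/4}
\]
and
\[
|f(u)-f(v)|\lesssim|u-v|\big(|P_{\le A^{1/4}}u|^4+|P_{>A^{1/4}}u|^4+|u-v|^4\big).
\]
Since $\|u-v\|_2\lesssim A^{-3/4}$ and $\|P_{\le A^{1/4}}u\|_\infty^4\lesssim A^{1/2}$, we obtain
\begin{equation}\label{N}
\mathcal N(A)\lesssim A^{-1/4}+\mathcal S(A^{1/4})^5 .
\end{equation}

Let $u^L$ be the free solution which has the same data as $u$ at time $4$. By \eqref{str} and scaling, $\|P_{>A}(u-u^L)\|_{S([1,2])}\lesssim\mathcal N(A)$. By \eqref{nowaste},
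\[
P_Nu^L(t)=\int_4^\infty K(t-s)P_Nf(u(s))\,ds .
\]
We apply \eqref{disp} and \eqref{nl2} on each interval $[2^j,2^{j+1}]$, and then Bernstein's inequality. For $t\in[1,2]$ this gives
\[
\|P_Nu^L(t)\|_{10}\lesssim N^{1/5}\sum_{j\ge2}(2^jN)^{-2/3}\lesssim N^{-7/15}.
\]
Together with \eqref{N}, we arrive at
\begin{equation}\label{rec}
\mathcal S(A)\le C_1\big(A^{-1/4}+\mathcal S(A^{1/4})^5\big).
\end{equation}

Choose $\epsilon>0$ with $C_1\epsilon^4\le\frac12$. Then choose $A_0>1$ such that $\mathcal S(A_0)$ and $C_1A_0^{-1/8}$ are at most $\epsilon/2$. Finally choose $0<\gamma\le\frac18$ with $A_0^{4\gamma}\le2$. The bound $\mathcal S(A)\le\epsilon A^{-\gamma}$ holds on $[A_0,A_0^4]$, and \eqref{rec} propagates it to all $A\ge A_0$. Each further use of \eqref{rec} improves $\gamma$ to $\min(\frac54\gamma,\frac14)$. Hence $\mathcal S(A)+\mathcal N(A)\lesssim A^{-1/4}$.

By \eqref{str} and \eqref{nowaste}, on $[1,\infty)$ we now have
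\[
\|P_{>A}\vec u\|_{L^\infty\HH}+\|P_{>A}u\|_{L^4L^{12}}\lesssim\sum_{j\ge0}\mathcal N(2^jA)\lesssim A^{-1/4}.
\]
Bernstein's inequality bounds $u$ in $L^4L^{60}$ and $\nabla u$ in $L^\infty L^{30/13}$. So $\nabla f(u)$ is bounded in $L^1([1,\infty);L^2)$. We apply the energy inequality to frequency truncations of $\nabla u$, starting from $t=\infty$ by \eqref{nowaste}. After rescaling, this gives $\|\nabla\vec u(t)\|_\HH\lesssim t^{-1}$. In particular $\|u(t)\|_\infty\lesssim t^{-1/2}$.

If $\|\nabla^ku(t)\|_2\lesssim t^{1-k}$, then $\|\nabla^kf(u)\|_2\lesssim\|u\|_\infty^4\|\nabla^ku\|_2\lesssim t^{-1-k}$. The same energy argument gives $\|\nabla^k\vec u(t)\|_\HH\lesssim t^{-k}$. Now \eqref{typeI} follows by induction, Sobolev embedding and the equation.
\end{proof}

\subsection{Exclusion of solutions of self-similar type}
Unique continuation was used to rule out blow-up limits in \cite{ESS,KM}, and Carleman estimates near null infinity appear in \cite{ASS}. Here we need one weight near a cone $|x|=\sigma t$ which works whether the speed is smaller than, equal to or larger than $\sigma$. For $0<\sigma_0<\sigma$ and $r=|x|$, let
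\[
\Gamma=\{\sigma_0t<r<\sigma t\},\qquad\Phi=\frac{\sigma t+r}{\sigma t-r}.
\]

\begin{lemma}\label{carl}
Let $c>0$, $c\notin[\sigma_0,\sigma)$, and let $b\in\R$. There are $C,\kappa_0$ such that for all $\kappa\ge\kappa_0$ and $v\in C_c^\infty(\Gamma)$,
\[
\|\Phi^\kappa t^{b-1}v\|_{L^2(\Gamma)}\le C\|\Phi^\kappa t^{b+1}\Box_cv\|_{L^2(\Gamma)} .
\]
\end{lemma}

\begin{proof}
If $c\ge\sigma$, put $(ct,r)=e^s(\cosh\rho,\sinh\rho)$ and $q=\sinh^{-2}\rho$. If $c<\sigma_0$, put $(ct,r)=e^s(\sinh\rho,\cosh\rho)$ and $q=-\cosh^{-2}\rho$. Then $dx\,dt=c^{-1}r^2e^{2s}\,ds\,d\rho\,d\omega$ and
\[
c^{-2}e^{2s}r\,\Box_cv=\mp\mathcal P(rv),\qquad\mathcal P=\partial_\rho^2-\partial_s^2+q(\rho)\Delta_{S^2}.
\]
For a function $\phi(\rho)$, let $w=e^{\phi+bs}rv$. Then $e^{\phi+bs}\mathcal P(rv)=\mathcal P_+w+\mathcal P_-w$, where
\[
\mathcal P_+=\mathcal P+\phi'^2-b^2,\qquad\mathcal P_-=-2\phi'\partial_\rho-\phi''+2b\partial_s .
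\]
Integration by parts in $L^2(ds\,d\rho\,d\omega)$ gives
\begin{equation}\label{comm}
2\langle\mathcal P_+w,\mathcal P_-w\rangle=\int4\phi''w_\rho^2+\big(4\phi'^2\phi''-\phi^{(4)}\big)w^2-2\phi'q'|\nabla_{S^2}w|^2 .
\end{equation}

Suppose that $c\ne\sigma$. Then $\rho$ varies in a bounded interval away from $0$, one end $\rho_*$ of which corresponds to $r=\sigma t$. Also $t\sim e^s$. We take
\[
\phi=\kappa\log\Phi=\kappa\log\frac{\sinh(\rho+\rho_*)}{\sinh|\rho-\rho_*|}.
\]
The assertion becomes $\|w\|\lesssim\|\mathcal P_+w+\mathcal P_-w\|$. In both coordinate systems $\phi'q'<0$. With $d=|\rho-\rho_*|$ we have
\[
|\phi'|\sim\kappa d^{-1},\qquad\phi''\sim\kappa d^{-2},\qquad|\phi^{(4)}|\lesssim\kappa d^{-4}.
\]
So \eqref{comm} is at least $\|w\|^2$ for large $\kappa$, which proves the assertion.

Suppose that $c=\sigma$. Then $\Phi=e^{2\rho}$ and $t\sim e^{s+\rho}$. We take $\phi=(2\kappa+b+1)\rho$. The assertion becomes $\|e^{-2\rho}w\|\lesssim\|\mathcal P_+w+\mathcal P_-w\|$. Now \eqref{comm} is nonnegative, so $\|\mathcal P_+w+\mathcal P_-w\|\ge\|\mathcal P_-w\|$. The assertion follows from
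\[
4\phi'\|e^{-2\rho}w\|^2=-\langle\mathcal P_-w,e^{-4\rho}w\rangle\le\|\mathcal P_-w\|\,\|e^{-2\rho}w\|.\qedhere
\]
\end{proof}

\begin{proposition}\label{noss}
In cases (D) and (E) there is no solution of self-similar type with positive energy.
\end{proposition}

\begin{proof}
Suppose that there is one. Let $\mathcal C$ be the set of all smooth solutions on $(0,\infty)$ which have the same energy, are supported in $\{r\le\bar ct\}$, and satisfy \eqref{typeI} with the same constants. This set is nonempty, invariant under $u\mapsto u^{(T)}$, and compact in $C^\infty_{loc}$. Hence there is a least $\sigma$ such that some $u\in\mathcal C$ is supported in $\{r\le\sigma t\}$. Since the energy is not zero, $\sigma>0$.

Fix this $u$. It vanishes to infinite order on the cone, so Taylor's formula gives
\begin{equation}\label{flat}
|\partial^\alpha u|\le C_{\alpha,k}\,t^{-1/2-|\alpha|}\Phi^{-k}\qquad\text{for }r<\sigma t\text{ and all }\alpha,k .
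\end{equation}

We first obtain a scalar inequality for each component. In case (D), $\Box_{c_j}^2u_j=-\Box_{c_j}f_j(u)$. In case (E),
\[
\Box_{c_1}\Box_{c_2}u=-\big(\partial_t^2-(c_1^2+c_2^2)\Delta-L\big)f(u).
\]
So in both cases there is a product $\mathcal D_j$ of two wave operators such that
\begin{equation}\label{ineq}
|\mathcal D_ju_j|\lesssim|u|^3|\partial u|^2+|u|^4|\partial^2u|\lesssim t^{-4}\Phi^{-1}|u| .
\end{equation}
Choose $\sigma_0$ so that no speed lies in $[\sigma_0,\sigma)$. Applying Lemma \ref{carl} twice, we get for all large $\kappa$
\begin{equation}\label{carl2}
\|\Phi^\kappa t^{-3/2}v_j\|_{L^2(\Gamma)}\le C\|\Phi^\kappa t^{5/2}\mathcal D_jv_j\|_{L^2(\Gamma)} .
\end{equation}

Let $\Phi_1$ be large. Let $\theta$ be smooth, with $\theta=0$ below $\Phi_1$ and $\theta=1$ above $2\Phi_1$. For $T\ge2$, let $\eta$ be supported in $[\frac12,2T]$ and equal to $1$ on $[1,T]$, with $|\eta^{(k)}|\lesssim t^{-k}$. By \eqref{flat} and a cutoff near $r=\sigma t$, we may take $v=\theta(\Phi)\eta(t)u$ in \eqref{carl2}. Three kinds of terms appear on the right.
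\begin{itemize}
\item The terms $\theta\eta\,\mathcal D_ju_j$ are absorbed by the left side after summing in $j$. This follows from \eqref{ineq} if $\Phi_1$ is large, independently of $\kappa$ and $T$.
\item The terms with a derivative on $\theta$ are $O(t^{-9/2})$ and supported where $\Phi\le2\Phi_1$.
\item The remaining terms are supported where $t\sim1$ or $t\sim T$. By \eqref{flat}, they contribute at most a constant $C_\kappa$ independent of $T$.
\end{itemize}
Thus $\|\Phi^\kappa t^{-3/2}v\|_{L^2}^2\lesssim(2\Phi_1)^{2\kappa}\log T+C_\kappa$, and therefore
\[
\frac1{\log T}\int_1^T\!\!\int_{\Phi\ge4\Phi_1}t^{-3}|u|^2\,dx\,dt\lesssim4^{-\kappa}+\frac{C_\kappa}{\log T}.
\]
Since $\kappa$ is arbitrary, the left side tends to zero as $T\to\infty$. By the pigeonhole principle there are $T_n$ such that
\[
\int_{T_n/n}^{nT_n}\!\int_{\Phi\ge4\Phi_1}t^{-3}|u|^2\,dx\,dt\to0 .
\]
This integral is scale invariant. So any limit of $u^{(T_n)}$ in $\mathcal C$ vanishes both for $r\ge\sigma t$ and for $\Phi\ge4\Phi_1$. This contradicts the minimality of $\sigma$.
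\end{proof}

\begin{proof}[Proof of Theorems \ref{thmD} and \ref{thmE}]
Corollary \ref{ss} and Proposition \ref{noss} show that $E_{max}=E_*$. Hence every solution in $\mathcal W$ has finite $S$ norm, bounded in terms of its energy. By Lemma \ref{local} it is global and scatters. When $F\ge0$ we have $\mathcal W=\HH$. The blow-up statement was proved in Section 2.4.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ASS} S. Alexakis, V. Schlue and A. Shao, Unique continuation from infinity for linear waves, Adv. Math. 286 (2016).
\bibitem{BG} H. Bahouri and P. G\'erard, High frequency approximation of solutions to critical nonlinear wave equations, Amer. J. Math. 121 (1999).
\bibitem{BS} H. Bahouri and J. Shatah, Decay estimates for the critical semilinear wave equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 15 (1998).
\bibitem{BM} R. Ba\~nuelos and P. M\'endez-Hern\'andez, Space-time Brownian motion and the Beurling-Ahlfors transform, Indiana Univ. Math. J. 52 (2003).
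\bibitem{BW} R. Ba\~nuelos and G. Wang, Sharp inequalities for martingales with applications to the Beurling-Ahlfors and Riesz transforms, Duke Math. J. 80 (1995).
\bibitem{BMS} L. E. Bocanegra-Rodr\'iguez, R. N. Monteiro and P. N. Seminario-Huertas, From global to robust exponential attractors for nonlinear elastic waves with variable Lam\'e coefficients, arXiv:2611.35412.
\bibitem{Bo} J. Bourgain, Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case, J. Amer. Math. Soc. 12 (1999).
\bibitem{Bu} D. L. Burkholder, Boundary value problems and sharp inequalities for martingale transforms, Ann. Probab. 12 (1984).
\bibitem{CN} T. Candy and K. Nakanishi, Scattering for the 4D Zakharov system below the ground state, arXiv:2606.19634.
\bibitem{DLW} W. Dai, M. Liu and C. Wang, Critical curve for three-dimensional radial wave systems with distinct speeds, arXiv:2611.07710.
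\bibitem{ESS} L. Escauriaza, G. Seregin and V. \v Sver\'ak, $L_{3,\infty}$-solutions of the Navier-Stokes equations and backward uniqueness, Russian Math. Surveys 58 (2003).
\bibitem{GLY} M. Gao, J. Li and H. Yin, Long time smooth solutions of 3D cubic quasilinear wave systems with small weakly decaying initial data, arXiv:2604.17683.
\bibitem{GMO} P. G\'erard, Y. Meyer and F. Oru, In\'egalit\'es de Sobolev pr\'ecis\'ees, S\'eminaire EDP, \'Ecole Polytechnique, 1996--1997.
\bibitem{GV} J. Ginibre and G. Velo, Generalized Strichartz inequalities for the wave equation, J. Funct. Anal. 133 (1995).
\bibitem{Gr} M. Grillakis, Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity, Ann. of Math. 132 (1990).
\bibitem{IKN} T. Inui, K. Komada and K. Nishimura, Scattering of non-radial solutions for the fourth-order Schr\"odinger equation with $\dot H^{1/2}$-critical and supercritical nonlinearity, arXiv:2610.05802.
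\bibitem{IN} T. Inui and K. Nishimura, Scattering for the quadratic NLS system in $\R^5$ without mass resonance or radial symmetry, arXiv:2609.32364.
\bibitem{KM} C. Kenig and F. Merle, Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation, Acta Math. 201 (2008).
\bibitem{KTV} R. Killip, T. Tao and M. Visan, The cubic nonlinear Schr\"odinger equation in two dimensions with radial data, J. Eur. Math. Soc. 11 (2009).
\bibitem{Le} H. Levine, Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$, Trans. Amer. Math. Soc. 192 (1974).
\bibitem{MZ} Q. Miao and J. Zheng, The defocusing energy-critical Klein-Gordon-Hartree equation, arXiv, August 2019.
\bibitem{NV} F. Nazarov and A. Volberg, Heating of the Ahlfors-Beurling operator, and estimates of its norm, St. Petersburg Math. J. 15 (2004).
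\bibitem{Pa} B. Pausader, Scattering for the defocusing beam equation in low dimensions, Indiana Univ. Math. J. 59 (2010).
\bibitem{SS} J. Shatah and M. Struwe, Well-posedness in the energy space for semilinear wave equations with critical growth, Internat. Math. Res. Notices (1994).
\bibitem{Si} T. Sideris, Nonresonance and global existence of prestressed nonlinear elastic waves, Ann. of Math. 151 (2000).
\bibitem{ST} T. Sideris and S.-Y. Tu, Global existence for systems of nonlinear wave equations in 3D with multiple speeds, SIAM J. Math. Anal. 33 (2001).
\bibitem{St} M. Struwe, Globally regular solutions to the $u^5$ Klein-Gordon equation, Ann. Scuola Norm. Sup. Pisa 15 (1988).
\bibitem{Ta} G. Talenti, Best constant in Sobolev inequality, Ann. Mat. Pura Appl. 110 (1976).
\end{thebibliography}

\end{document}
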